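\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ini}{\operatorname{in}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Structure and Number of Subalgebras of Finite-Dimensional Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We describe all subalgebras of a finite-dimensional associative or Lie algebra $B$, up to an error of lower order. Every subalgebra is close to a subspace lying between $I^2$ and $I$, where the subalgebra $I$ is computed by linear algebra from a short list of elements of $B$. This determines the dimension of each variety of subalgebras of $B$ to within $72(\dim B)^{5/3}$. In particular, the subalgebras of any associative algebra over an algebraically closed field depend on $(\frac14+o(1))\sigma^2$ parameters, where $\sigma$ is the largest number of arrows in the quiver of a basic subalgebra. For $M_n$ this gives $(\frac1{64}+o(1))n^4$ parameters, and for curve singularities with delta invariant $\delta$ it gives $(\frac18+o(1))\delta^2$. The same strategy determines the logarithm of the number of subgroups of $\GL_n(\FF_q)$ asymptotically, in each fixed characteristic.
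\footnote{2020 \textit{Mathematics Subject Classification}. Primary 16P10; Secondary 16S50, 17B05, 14H20, 20E07.\\ {\bf Keywords} subalgebra variety, split type, matrix algebra, trilinear form, enumeration}
\end{abstract}

\section*{Introduction}

Once the maximal subobjects of an algebraic structure are known, the next problem is to understand all of its subobjects. For associative algebras the first step is complete. Racine \cite{Rac} treated central simple algebras, and Iovanov and Sistko \cite{IS} classified the maximal subalgebras of every finite-dimensional algebra. They found two types. Those of semisimple type come from the quotient by the radical $J$. Those of split type are obtained by removing a piece of $J/J^2$, which for a basic algebra means deleting an arrow. Sistko \cite{Sis} went on to study the projective varieties of subalgebras of a given dimension, and Sercombe and Shalev \cite{SS} counted maximal subalgebras over finite fields.

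Every subalgebra is reached by a chain of maximal ones, but the radical and its square change at each step, and iterating the classification gives little control over the result. No list can be expected either, since every algebra embeds in a matrix algebra. Given a finite-dimensional algebra $B$, we therefore ask:
\begin{enumerate}
\item Is there one construction which accounts, approximately, for all subalgebras of $B$?
\item On how many parameters do the subalgebras of $B$ depend?
\end{enumerate}
We answer both questions. The construction is the following. If $I\subseteq B$ is closed under multiplication, then so is every subspace between $I^2$ and $I$. By itself this says nothing about a given subalgebra $A$, as one may take $I=A$. The content of our main theorem is that a small family of $I$'s suffices.

For a list $s=(x_1,\dots,x_r,y_1,\dots,y_r)$ of elements of $B$, put
\begin{align*}
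Q(s)&=\operatorname{span}\{x_iy_j\mid 1\le i,j\le r\},\\
C(s)&=\{b\in B\mid x_ib\in Q(s)\text{ and }by_i\in Q(s)\text{ for all }i\},\\
I(s)&=\text{the subalgebra generated by }\{c\in C(s)\mid C(s)^2c\subseteq C(s)^2\}.
\end{align*}
Here subalgebras need not contain an identity element; Remark \ref{r.unit} covers the other convention.

\begin{theorem}\label{t.structure}
Let $B$ be an associative or Lie algebra of dimension $N\ge1$ over a field with more than $6N^2$ elements. Let $\lambda\ge\sqrt N$ be an integer, and set $r=8\lambda+9$ and $k=2N/\lambda$. For every subalgebra $A\subseteq B$ there is $s\in B^{2r}$ such that $I=I(s)$ satisfies
$$\dim A/(A\cap I)\le k+2k^2,\qquad \dim I^2/(A\cap I^2)\le k .$$
\end{theorem}

For $\lambda=\lceil N^{2/3}\rceil$, the list has length $O(N^{2/3})$ and both errors are $O(N^{2/3})$. In the language of \cite{IS}, one reaches $A$ from $I(s)$ by steps of split type, all taken in the single space $I/I^2$, followed by $O(N^{2/3})$ arbitrary minimal steps down and up.

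Let $\Sub_d(B)$ be the closed subset of the Grassmannian consisting of the $d$-dimensional subalgebras, and let $\Sub(B)$ be the disjoint union of these sets. Define
$$\sigma(B)=\max_I\ \dim I/I^2,\qquad \mu_d(B)=\max_I\ (d-\dim I^2)(\dim I-d),$$
where $I$ runs over the subalgebras of $B$. In the second maximum we require $\dim I^2\le d\le\dim I$. An empty maximum, and the dimension of the empty set, are read as $0$.

\begin{theorem}\label{t.dim}
Let $B$ be an associative or Lie algebra of dimension $N\ge2$ over a field $\KK$, and let $\sigma=\sigma(B)$. All implied constants below are absolute.\\
(a) If $\KK$ is algebraically closed, then for every $d$,
$$\mu_d(B)\le\dim\Sub_d(B)\le\mu_d(B)+72N^{5/3}.$$
Hence $\dim\Sub(B)=\sigma^2/4+O(N^{5/3})$.\\
(b) If moreover $B$ is associative with identity and $\sigma\ge2$, then, regardless of $N$,
$$\dim\Sub(B)=\sigma^2/4+O\big((\sigma\log\sigma)^{5/3}\big).$$
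(c) If $\KK=\FF_q$, then $B$ has $q^{\sigma^2/4+O(N^{5/3}\log^2N)}$ subalgebras.
\end{theorem}

To our knowledge the leading term was not previously known even for matrix algebras. We show that $\dim\Sub(M_n(\KK))=n^4/64+O(n^{10/3})$. Thus, to first order, the whole matrix algebra has no more subalgebras than Schur's commutative algebra \cite{Sch} of dimension $\lfloor n^2/4\rfloor+1$. We also show that the families which Mumford \cite{Mum} used to produce non-smoothable curves are asymptotically the largest families of curve singularities. Finally, we prove the analogue for $\GL_n(\FF_q)$, in fixed characteristic, of Pyber's conjecture \cite{Pyb} that $S_n$ has $2^{(1/16+o(1))n^2}$ subgroups, which was settled by Roney-Dougal and Tracey \cite{RT}. These results are asymptotic: we do not determine exact dimensions, and we do not claim that the exponent $5/3$ is optimal.

The lower bounds are classical in spirit. Subspaces of a section with zero multiplication were used by Higman \cite{Hig} for $p$-groups, by Mumford for curves, and by Brakenhoff \cite{Bra} for orders in number fields. For the upper bounds we borrow two ideas. One is Sims' observation \cite{Sim} that most of a bilinear product is already seen on few elements. The other is the container method of combinatorics \cite{BMS,ST}, in which each object is placed in a larger one that is determined by a short fingerprint. Theorem \ref{t.structure} is a container theorem for subspaces, in which the fingerprint consists of generic vectors. The tangent space argument behind it goes back to Flanders \cite{Fla}, and related arguments are used in \cite{AKZ,CM} to compare ranks of tensors.

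There are four sections. The first proves a statement about trilinear forms. The second applies it to multiplication and proves Theorem \ref{t.structure}. The third proves Theorem \ref{t.dim}. The fourth treats quivers, incidence algebras and matrix algebras, then curve singularities, and then linear groups.

\section{Trilinear Forms and Generic Vectors}

Throughout, $\KK$ is a field. For subspaces $U,V$ of an algebra, $UV$ is the span of the products $uv$; in a Lie algebra the product is the bracket. We write
$$e(U,V)=\dim U/(U\cap V).$$
This number is increasing in $U$ and decreasing in $V$, and
$$e(U,V\cap W)\le e(U,V)+e(U,W),\qquad e(U,W)\le e(U,V)+e(V,W).$$
We often use that a nonzero polynomial of degree less than $|\KK|$ is nonzero at some $\KK$-point.

\begin{definition}
A trilinear form $\tau:U\times V\times W\to\KK$ is {\bf $\ell$-regular} if, for all subspaces $V_1\subseteq V$ and $W_1\subseteq W$,
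$$\dim\{u\in U\mid\tau(u,V_1,W_1)=0\}\le\ell\,(\codim V_1+\codim W_1).$$
\end{definition}

\noindent In particular, $\tau(u,V,W)=0$ then forces $u=0$. We will show that this can be tested on a few vectors of $V$ and $W$. The following fact is well known; compare \cite{Fla}.

\begin{lemma}\label{l.fl}
Suppose a bilinear form depends polynomially on some parameters. At a point where it has its generic rank, each of its directional derivatives vanishes on the product of its left and right kernels.
\end{lemma}

\begin{proof}
Let the rank be $\kappa$, and choose bases in which the matrix at the given point is $\operatorname{diag}(1_\kappa,0)$. For $i,j>\kappa$, the minor on rows $1,\dots,\kappa,i$ and columns $1,\dots,\kappa,j$ is the zero polynomial. Its derivative at the point is the derivative of the $(i,j)$ entry.
\end{proof}

\begin{proposition}\label{p.detect}
Let $\tau:U\times V\times W\to\KK$ be $\ell$-regular, where the three spaces have dimension at most $N$ and $|\KK|>4N^2$. Suppose $r>8\ell$ and $r^2>4N$. Then there is a nonzero polynomial $P$ on $V^r\times W^r$, of degree at most $2N$, such that the map
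$$U\longrightarrow M_r(\KK),\qquad u\longmapsto\big(\tau(u,v_i,w_j)\big)_{i,j}$$
is injective whenever $P(v_1,\dots,v_r,w_1,\dots,w_r)\ne0$.
\end{proposition}

\begin{proof}
The matrix of this map has quadratic entries in the coordinates of the $v_i$ and $w_j$. It suffices to show that some minor of size $\dim U$ is a nonzero polynomial. Suppose not. By Cramer's rule there is a nonzero polynomial map $u:V^r\times W^r\to U$, of degree at most $2N-2$, such that identically
\begin{equation}\label{e.id}
\tau(u,v_i,w_j)=0\qquad(1\le i,j\le r).
\end{equation}
Consider the bilinear forms
$$\beta(v,w)=\tau(u,v,w)\ \text{ on }V\times W,\qquad
\gamma(v,c)=\beta\Big(v,\sum_jc_jw_j\Big)\ \text{ on }V\times\KK^r .$$
Let $\kappa$ and $a$ be their generic ranks, and put $m=\min(\kappa,r)$. Then $a\le m$, and $\kappa\ge1$ by regularity. Each rank is witnessed by a minor of degree at most $2N^2$, so both are attained at one $\KK$-point. Fix such a point, and let $T\subseteq U$ be the image of the differential of $u$ there. We estimate $\dim T$ in three ways.

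First, by Lemma \ref{l.fl}, for each $\dot u\in T$ the form $\tau(\dot u,-,-)$ vanishes on the product of the two kernels of $\beta$. Both kernels have codimension $\kappa$, so
\begin{equation}\label{e.up}
\dim T\le\min(2\ell\kappa,N).
\end{equation}

Second, differentiate \eqref{e.id} in a direction $(\dot v_1,\dots,\dot v_r,0,\dots,0)$, and let $\dot u\in T$ be the corresponding derivative of $u$. This gives
$$\tau(\dot u,v_i,w_j)=-\beta(\dot v_i,w_j).$$
As the $\dot v_i$ vary, the $r$ rows of the matrix on the right range independently over a space of dimension $a$. The matrix on the left is a linear function of $\dot u$. Hence $\dim T\ge ra$.

Third, let $V_0\subseteq V$ and $C_0\subseteq\KK^r$ be the kernels of $\gamma$. Both have codimension $a$. Lemma \ref{l.fl} for $\gamma$, in a direction $(0,\dots,0,\dot w_1,\dots,\dot w_r)$, gives
$$\tau\Big(\dot u,v,\sum_jc_jw_j\Big)=-\beta\Big(v,\sum_jc_j\dot w_j\Big)\qquad(v\in V_0,\ c\in C_0).$$
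Here $c\mapsto\sum c_j\dot w_j$ is an arbitrary linear map $C_0\to W$, and $\beta$ has rank at least $\kappa-a$ on $V_0\times W$. So the forms on the right fill a space of dimension at least $(\kappa-a)(r-a)$. The left side is again linear in $\dot u$, and hence $\dim T\ge(\kappa-a)(r-a)$.

Use the second estimate if $a\ge m/2$, and the third otherwise. In both cases $\dim T\ge rm/4$. By \eqref{e.up}, this gives $r\le8\ell$ if $m=\kappa$, and $r^2\le4N$ if $m=r$. Both are excluded by hypothesis.
\end{proof}

\section{General Results}

In this section $B$ is an associative or Lie algebra of dimension $N$. We begin with the basic construction.

\begin{example}[Subalgebras of split type]\label{e.split}
Let $I\subseteq B$ be a subalgebra. Every subspace $E$ with $I^2\subseteq E\subseteq I$ is a subalgebra. Those of dimension $d$ form a Grassmannian of dimension $(d-\dim I^2)(\dim I-d)$. If $B$ is local with residue field $\KK$, $I$ is its radical and $E$ is a hyperplane of $I$, then $\KK+E$ is a maximal subalgebra of split type in the sense of \cite{IS}.
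\end{example}

Multiplication on a given subalgebra $A$ need not be regular, because a few elements, such as an identity, may be responsible for most of $A^2$. We remove this obstruction by an extremal choice. The two factors and the target are allowed to vary separately, and moving away from $A$ is penalized.

\begin{lemma}\label{l.reg}
Let $A\subseteq B$ be a subalgebra and $\lambda>0$. There are subspaces $X,Y,Q\subseteq B$ with $XY\subseteq Q$ and
$$e(A,X)+e(A,Y)+e(Q,A)\le2N/\lambda,$$
such that the following three forms are $(\lambda+1)$-regular:
\begin{enumerate}
\item[(i)] $Q^*\times X\times Y\to\KK$, \ $(\varphi,x,y)\mapsto\varphi(xy)$;
\item[(ii)] $(B/X)\times Y\times(B/Q)^*\to\KK$, \ $(b,y,\varphi)\mapsto\varphi(by)$;
\item[(iii)] $(B/Y)\times X\times(B/Q)^*\to\KK$, \ $(b,x,\varphi)\mapsto\varphi(xb)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among all triples of subspaces with $XY\subseteq Q$, choose one minimizing
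$$\Phi=\dim Q-\dim X-\dim Y+\lambda\big(e(A,X)+e(A,Y)+e(Q,A)\big).$$
The triple $(A,A,A)$ shows that the minimum is at most $0$. Since $\dim X+\dim Y\le2N$, the stated inequality follows.

Shrinking $X$ or $Y$ by one dimension, or enlarging $Q$ by one dimension, raises $\Phi$ by at most $\lambda+1$. Each of the opposite changes lowers $\Phi$ by at least $1$.

For (i), let $X_1\subseteq X$ and $Y_1\subseteq Y$. Comparison with the triple $(X_1,Y_1,X_1Y_1)$ gives
$$\dim Q/X_1Y_1\le(\lambda+1)(\dim X/X_1+\dim Y/Y_1).$$
The left side is the dimension of the space of $\varphi\in Q^*$ vanishing on $X_1Y_1$, as required.

For (ii), let $Y_1\subseteq Y$. A subspace of $(B/Q)^*$ has the form $(B/Q_1)^*$ with $Q_1\supseteq Q$, and its codimension is $\dim Q_1/Q$. Put $X_1=\{b\mid bY_1\subseteq Q_1\}$, which contains $X$. Comparison with $(X_1,Y_1,Q_1)$ gives
$$\dim X_1/X\le(\lambda+1)(\dim Y/Y_1+\dim Q_1/Q).$$
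This proves (ii), and (iii) is symmetric.
\end{proof}

\begin{proposition}\label{p.cont}
Let $\KK,\lambda,r,k$ be as in Theorem \ref{t.structure}. For each subalgebra $A\subseteq B$ there is $s\in B^{2r}$ such that $C=C(s)$ satisfies
$$e(A,C)+e(C^2,A)\le k .$$
\end{proposition}

\begin{proof}
Take $X,Y,Q$ from Lemma \ref{l.reg}. As $r>8(\lambda+1)$ and $r^2>4N$, Proposition \ref{p.detect} applies to all three forms. In cases (ii) and (iii), fix values of the $r$ variables in $(B/Q)^*$ for which the resulting polynomial in the other variables is nonzero. We obtain three nonzero polynomials on $X^r\times Y^r$. Their product has degree at most $6N$, so it is nonzero at some point $s=(x_1,\dots,x_r,y_1,\dots,y_r)$.

Injectivity in case (i) says that the products $x_iy_j$ span $Q$. Injectivity in cases (ii) and (iii), together with $XY\subseteq Q$, gives
$$X=\{b\mid by_j\in Q\text{ for all }j\},\qquad Y=\{b\mid x_ib\in Q\text{ for all }i\}.$$
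Thus $Q(s)=Q$ and $C=X\cap Y$. It follows that $e(A,C)\le e(A,X)+e(A,Y)$. Also $C^2\subseteq Q$, so $e(C^2,A)\le e(Q,A)$.
\end{proof}

The space $C$ is only approximately closed under multiplication. The next lemma replaces it by a subalgebra. It is the one place in this section where associativity, or the Jacobi identity, is used.

\begin{lemma}\label{l.close}
Let $C\subseteq B$ be a subspace and $h=e(C^2,C)$. Let $I$ be the subalgebra generated by $C_1=\{c\in C\mid C^2c\subseteq C^2\}$. Then $e(C,I)\le2h^2$ and $I^2\subseteq C^2$.
\end{lemma}

\begin{proof}
Choose $a_i,b_i\in C$, for $1\le i\le h$, such that the products $a_ib_i$ span $C^2$ modulo $C^2\cap C$. On $c\in C$ impose the $2h$ conditions $a_ic\in C$ and $b_ic\in C$. Each is the vanishing of a linear map $C\to C^2/(C^2\cap C)$, so together they define a subspace of codimension at most $2h^2$.

For $c$ in this subspace, $(a_ib_i)c$ equals $a_i(b_ic)$ in the associative case and $a_i(b_ic)-b_i(a_ic)$ in the Lie case. Either way it lies in $C^2$. Since also $(C^2\cap C)c\subseteq C^2$, we get $c\in C_1$. Hence $e(C,I)\le\dim C/C_1\le2h^2$.

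In both cases $I^2$ is spanned by the left-normed products $(\cdots(c_1c_2)\cdots)c_j$ with $j\ge2$ and $c_i\in C_1$. These lie in $C^2$ by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.structure}]
Choose $s$ as in Proposition \ref{p.cont}, and let $C=C(s)$ and $I=I(s)$. Then $e(C^2,C)\le e(C^2,A)+e(A,C)\le k$. By Lemma \ref{l.close},
$$e(A,I)\le e(A,C)+e(C,I)\le k+2k^2,\qquad e(I^2,A)\le e(C^2,A)\le k.\qedhere$$
\end{proof}

\section{The Number of Subalgebras}

All lower bounds in Theorem \ref{t.dim} come from Example \ref{e.split}; note that $\max_d\mu_d(B)=\lfloor\sigma^2/4\rfloor$. It remains to prove the upper bounds.

\subsection{Algebraically Closed Fields}

\begin{proof}[Proof of Theorem \ref{t.dim}(a)]
Take $\lambda=\lceil N^{2/3}\rceil$ and write $k'=k+2k^2$. Then
$$r\le25N^{2/3},\qquad k\le2N^{1/3},\qquad k'\le10N^{2/3}.$$
Consider the tuples $(s,E,D,A)$, where $s\in B^{2r}$ and $E,D,A$ are subspaces of $B$ such that
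\begin{gather*}
I(s)^2\subseteq E\subseteq I(s),\qquad D\subseteq E\cap A,\\
\dim E/D\le k,\qquad\dim A/D\le k',\qquad\dim A=d .
\end{gather*}
They form a constructible set, since $I(s)$ and $I(s)^2$ are obtained from $s$ by a bounded number of operations of linear algebra. By Theorem \ref{t.structure}, every $A\in\Sub_d(B)$ occurs in such a tuple: take $D=A\cap I(s)$ and $E=D+I(s)^2$.

We bound the dimension of this set by choosing the entries in order. The list $s$ contributes $2rN$. Given $I=I(s)$, the function
$$t\longmapsto\max\{0,(t-\dim I^2)(\dim I-t)\}$$
is Lipschitz with constant $N$, and its value at $d$ is at most $\mu_d(B)$. Since $|\dim E-d|\le k'$, the choice of $E$ contributes at most $\mu_d(B)+k'N$. The choices of $D$ and $A$ contribute at most $kN$ and $k'N$. Therefore
$$\dim\Sub_d(B)\le\mu_d(B)+(2r+k+2k')N\le\mu_d(B)+72N^{5/3}.\qedhere$$
\end{proof}

For associative algebras the error term is always of lower order, because $\sigma(B)$ is nearly as large as $\dim B$ once the factors $\KK$ are removed.

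\begin{proof}[Proof of Theorem \ref{t.dim}(b)]
Write $B=B_0\times\KK^t$, where $B_0$ has no direct factor $\KK$. A subalgebra of $B$ is determined by its images $A_0\subseteq B_0$ and $A_1\subseteq\KK^t$, a quotient of $A_1$, and a surjection from $A_0$ onto this quotient. The algebra $\KK^t$ has finitely many subquotients, each a power of $\KK$, and $A_0$ has finitely many homomorphisms to $\KK$. So the projection $\Sub(B)\to\Sub(B_0)$ has finite fibers. Since $\sigma(B_0)\le\sigma$, part (a) reduces us to showing that $N_0=\dim B_0$ is $O(\sigma\log\sigma)$.

Let $J$ be the radical of $B_0$. Each quotient $J^{2^i}/J^{2^{i+1}}$ has dimension at most $\sigma$, so $\dim J\le\sigma\lceil\log_2N_0\rceil$. By the Wedderburn--Malcev theorem, $B_0=J\oplus\prod_iM_{n_i}(\KK)$. Taking an off-diagonal block in each matrix factor gives a subalgebra with zero multiplication, of dimension $\sum_i\lfloor n_i^2/4\rfloor$. Hence the factors with $n_i\ge2$ have total dimension at most $5\sigma$.

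If $\epsilon$ is the identity of a factor with $n_i=1$, then $\epsilon J$ or $J\epsilon$ is nonzero, as otherwise $\KK\epsilon$ would be a direct factor of $B_0$. So there are at most $2\dim J$ such factors. Altogether $N_0\le3\sigma\lceil\log_2N_0\rceil+5\sigma$, which gives the claim.
\end{proof}

\begin{remark}\label{r.unit}
Let $B$ be associative with identity. Theorem \ref{t.dim} also holds for subalgebras containing $1$, with a loss of $O(N)$ in the first lower bound of (a). Indeed, these are among the subalgebras counted above, and every subspace between $\KK+I^2$ and $\KK+I$ is one of them.

Suppose also that $\KK$ is algebraically closed. A semisimple complement to the radical $J(I)$ of a subalgebra $I$ lies in $I^2$, so $\dim I/I^2\le\dim J(I)/J(I)^2$. The right side is the number of arrows in the quiver of the local algebra $\KK+J(I)$. Thus $\sigma(B)$ is the largest number of arrows in the quiver of a basic subalgebra of $B$.
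\end{remark}

\subsection{Finite Fields}

A small field may have no generic vectors, so we choose them in an extension and descend.

\begin{proof}[Proof of Theorem \ref{t.dim}(c)]
Let $L/\FF_q$ have degree $f=\lceil\log_2(7N^2)\rceil$, and keep $\lambda=\lceil N^{2/3}\rceil$. For a subalgebra $A\subseteq B$, apply Proposition \ref{p.cont} to $A_L\subseteq B_L$. This gives $s\in B_L^{2r}$. Put $C=C(s)\cap B$.

By Galois descent, $C_L$ is the intersection of the $f$ conjugates of $C(s)$. Since $A_L$ is Galois stable, $e(A,C)\le f\,e(A_L,C(s))$. Also $e(C^2,A)\le e(C(s)^2,A_L)$. Hence $e(A,C)+e(C^2,A)\le fk$. Lemma \ref{l.close} now gives a subalgebra $I\subseteq B$, depending only on $s$, with
$$e(A,I)\le fk+2f^2k^2,\qquad e(I^2,A)\le fk .$$

There are $q^{2frN}$ choices of $s$. An $m$-dimensional space has at most $4q^{j(m-j)}$ subspaces of dimension $j$. So, given $s$, there are at most $4(N+1)q^{\sigma^2/4}$ choices of $E=(A\cap I)+I^2$. Given $E$, there are at most $q^{O(f^2N^{5/3})}$ choices of $A\cap I$ and then of $A$. Multiplying these bounds proves the claim.
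\end{proof}

\section{Applications and Examples}

\subsection{Quivers, Incidence Algebras and Matrix Algebras}

For many algebras, computing $\sigma$ and $\mu_d$ is a finite combinatorial problem.

\begin{proposition}\label{p.mono}
Let $B$ be a finite-dimensional quotient of a path algebra by monomial relations, with its basis of nonzero paths, or the incidence algebra of a finite quasi-ordered set, with its basis of matrix units. Then the maxima defining $\sigma(B)$ and $\mu_d(B)$ may be taken over subalgebras spanned by basis elements.
\end{proposition}

\begin{proof}
Order paths by length and then lexicographically. Order the matrix units $e_{ij}$ by the weight $2^i-2^j$, breaking the ties among the $e_{ii}$ arbitrarily. Let $\ini(x)$ be the largest basis element occurring in $x\ne0$. In both cases $\ini(xy)=\ini(x)\ini(y)$ whenever the right side is nonzero.

For a subspace $U$, let $\ini(U)$ be the span of its leading terms; it has the same dimension as $U$. For a subalgebra $I$ we get $\ini(I)^2\subseteq\ini(I^2)\subseteq\ini(I)$. So $\ini(I)$ is a subalgebra of the same dimension as $I$, and its square has dimension at most $\dim I^2$.
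\end{proof}

\begin{theorem}\label{t.matrix}
Let $\KK$ be algebraically closed. Then
$$\dim\Sub(M_n(\KK))=\frac{n^4}{64}+O(n^{10/3}),$$
and the same formula holds for the Lie algebra $\mathfrak{gl}_n(\KK)$. Up to the same error,
$$\dim\Sub_d(M_n(\KK))=\begin{cases}d\,(n^2/4-d)&\text{if }0\le d\le n^2/8,\\ n^4/64&\text{if }n^2/8\le d\le3n^2/16.\end{cases}$$
Each of $M_n(\FF_q)$ and $\mathfrak{gl}_n(\FF_q)$ has $q^{n^4/64+O(n^{10/3}\log^2n)}$ subalgebras.
\end{theorem}

\begin{proof}
Put $m=\lfloor n^2/4\rfloor$. Over any field, let $I\subseteq M_n$ be a subalgebra spanned by matrix units, and draw an arrow $i\to j$ whenever $e_{ij}\in I\setminus I^2$. There is no oriented cycle, since a cycle through $i$ gives $e_{ii}\in I$ and then $e_{ij}=e_{ii}e_{ij}\in I^2$. There is no transitive triangle either. So we have a simple graph without triangles, and by Mantel's theorem it has at most $m$ edges. Thus $\sigma(M_n)\le m$, and $\mu_d\le d(m-d)$ for $d\le m/2$.

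Conversely, let $I$ consist of the strictly block upper triangular matrices with block sizes $a,\lfloor n/2\rfloor,c$, where $a+c=\lceil n/2\rceil$. Then $\dim I/I^2=m$ and $\dim I^2=ac$. Taking $a=0$ gives $\mu_d=d(m-d)$ for $d\le m/2$. As $a$ varies, $ac$ runs from $0$ to $n^2/16+O(n)$ in steps of size at most $n$. So $\mu_d=m^2/4+O(n^2)$ for $m/2\le d\le3n^2/16$.

For a Lie subalgebra $I\subseteq\mathfrak{gl}_n$, draw an arrow $i\to j$ when $i\ne j$ and $e_{ij}\in\ini(I)\setminus\ini(I^2)$. If $i,j,l$ are distinct and $e_{ij},e_{jl}\in\ini(I)$, then $e_{il}\in\ini(I^2)$. Repeated use of this rule excludes transitive and cyclic triangles, and shows that the $2$-cycles are disjoint. Allowing $n$ for the diagonal, we get $m\le\sigma(\mathfrak{gl}_n)\le m+3n/2$. All the assertions now follow from Theorem \ref{t.dim}.
\end{proof}

\noindent The three-block algebras in this proof are linear versions of the three-layer posets which dominate the Kleitman--Rothschild enumeration of partial orders \cite{KR}.

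\subsection{Curve Singularities}

Let $\KK$ be algebraically closed and $R=\KK[[t]]^b$. A curve singularity with $b$ parametrized branches and delta invariant $\delta$ is a local subalgebra $A\subseteq R$, containing $1$, of codimension $\delta$. Its conductor has codimension at most $2\delta$ in $R$ \cite[Ch.~IV, \S11]{Ser}. So these singularities form a variety $T_{\delta,b}$, which is a finite union of closed subsets of the varieties $\Sub_\delta(R/\mathfrak c)$, with $\mathfrak c$ running over the ideals of codimension $2\delta$. Such varieties were studied by Ishii \cite{Ish}.

\begin{theorem}
For all $b$ we have $\dim T_{\delta,b}\le\delta^2/8+72(2\delta)^{5/3}$. If $b\le3\delta/4$, then
$$\dim T_{\delta,b}=\frac{\delta^2}{8}+O(\delta^{5/3}).$$
\end{theorem}

\begin{proof}
Let $I\subseteq R/\mathfrak c$ be a subalgebra of codimension $c\le\delta$, with preimage $\tilde I\subseteq R$. Since $\KK$ is infinite, some $x\in\tilde I$ has the least possible order of vanishing on all branches at once. Then $\tilde I\subseteq xR$, so $\dim R/xR\le c$. As $x$ is not a zero divisor, $\dim R/x\tilde I\le2c$. Hence $I^2$ has codimension at most $2c$, and
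$$(\delta-\dim I^2)(\dim I-\delta)\le(2c-\delta)(\delta-c)\le\delta^2/8 .$$
Theorem \ref{t.dim}(a) gives the upper bound.

The lower bound is Mumford's construction \cite{Mum}. Choose an ideal $I$ of codimension $c=\lceil3\delta/4\rceil\ge b$ in $R$, contained in the radical of $R$. The subspaces of codimension $\delta$ between $\KK+I^2$ and $\KK+I$ are local subalgebras. They form a Grassmannian of dimension $(2c-1-\delta)(\delta+1-c)=\delta^2/8+O(\delta)$.
\end{proof}

\subsection{Subgroups of General Linear Groups}

Commutation in a group is not bilinear, so Proposition \ref{p.detect} does not apply. The penalized extremal choices still work, and the following two theorems replace the linear algebra. The {\bf distance} between subgroups $H$ and $E$ is $|H:H\cap E|\,|E:H\cap E|$.
\begin{enumerate}
\item[(BL)] (Schlichting; Bergman and Lenstra \cite{BL}.) If $E\le H$ and $|E:E\cap E^h|\le c$ for all $h\in H$, then $H$ has a normal subgroup whose distance from $E$ is bounded in terms of $c$.
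\item[(DS)] (Detomi and Shumyatsky \cite{DS}; P.~M.~Neumann when $A=C$.) Let $A\le C$ be finite groups, and suppose random elements of $A$ and $C$ commute with probability at least $\varepsilon$. Then there are $A_0\le A$ and a normal subgroup $C_0$ of $C$ such that $|A:A_0|$, $|C:C_0|$ and $|[A_0,C_0]|$ are bounded in terms of $\varepsilon$.
\end{enumerate}
Write $\nu(G)$ for the number of subgroups of a finite group $G$.

\begin{theorem}\label{t.pgroup}
Fix a prime $p$. If $|G|=p^N$, then, uniformly in $G$ as $N\to\infty$,
$$\nu(G)=p^{o(N^2)}\max\{\nu(Z)\mid Z\text{ an abelian section of }G\}.$$
\end{theorem}

\begin{proof}
Only the upper bound needs proof. Fix an integer $\lambda\ge1$. ``Bounded'' will mean bounded in terms of $p$ and $\lambda$, and logarithms are to base $p$. Only $p^{O(N)}$ subgroups lie at bounded distance from a given one, since each is reached by boundedly many steps of index $p$, with at most $p^N$ choices per step. Let $H\le G$.

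{\it Step 1: a normal subgroup.} Choose $S\subseteq H$ maximizing $\log|\langle S\rangle|-\lambda|S|$, and put $E=\langle S\rangle$. Then $|S|\le N/\lambda$, and $|\langle E,T\rangle:E|\le p^{\lambda|T|}$ for all $T\subseteq H$. In particular $|E:E\cap E^h|\le p^\lambda$ for $h\in H$. By (BL), $H$ has a normal subgroup $E_0$ at bounded distance from $E$. In $\bar H=H/E_0$, any $M$ elements generate a subgroup of order at most $|E:E\cap E_0|\,p^{\lambda M}$. Fix a bounded even integer $M>2p^{8\lambda}$ for which this is at most $p^{2\lambda M}$.

{\it Step 2: the quotient is nearly abelian.} Choose $g_1,\dots,g_M\in\bar H$ independently and uniformly, and put $G_j=\langle g_1,\dots,g_j\rangle$. For some $j$ with $M/2\le j<M$, the mean of $\log|G_{j+1}:G_j|$ is at most $4\lambda$. So $|G_{j+1}:G_j|\le p^{8\lambda}<j$ with probability at least $1/2$. In that event two of the cosets $g_ag_{j+1}G_j$, with $a\le j$, coincide. Hence for some fixed $a<b\le j$, the element $g=g_b^{-1}g_a$ satisfies
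$$g_{j+1}^{-1}\,g\,g_{j+1}\in G_j$$
with probability at least $1/M^2$.

Given $g_1,\dots,g_j$, this event has probability at most $p^{2\lambda M}/|g^{\bar H}|$, where $g^{\bar H}$ is the conjugacy class of $g$. Since $g$ is uniformly distributed, the mean of $1/|g^{\bar H}|$ is the commuting probability of $\bar H$. That probability is therefore at least $M^{-2}p^{-2\lambda M}$. By (DS), $\bar H$ has a subgroup of bounded index whose derived subgroup has bounded order. Let $H_1$ and $E_1$ be the preimages of these two groups. Then $|H:H_1|$ is bounded, $E_1$ is at bounded distance from $E$, and $A=H_1/E_1$ is an abelian subgroup of $\Gamma=N_G(E_1)/E_1$.

{\it Step 3: an abelian section.} Choose $T\subseteq A$ minimizing $\log|C_\Gamma(T)|+\lambda|T|$, and let $C$ be the centralizer $C_\Gamma(T)$. Then $|T|\le N/\lambda$ and $A\le C$, and the centralizer in $C$ of any element of $A$ has index at most $p^\lambda$. Take $A_0$ and $C_0$ from (DS). The group $R=[A_0,C_0]$ is a normal subgroup of $C_0$ of bounded order. Let $Z$ be the center of $C_0/R$. The image of $A_0\cap C_0$ in $C_0/R$ lies in $Z$, and the preimage in $G$ of this image is at bounded distance from $H$.

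The abelian section $Z$ is determined by $S,E_1,T,C_0,R$, and there are at most $p^{2N^2/\lambda+O(N)}$ choices of these data. Thus $\nu(G)\le p^{2N^2/\lambda+O(N)}\max_Z\nu(Z)$, with an implied constant depending on $p$ and $\lambda$. As $\lambda$ was arbitrary, the theorem follows.
\end{proof}

\begin{corollary}
Fix a prime $p$, and let $q=p^f$ and $n\ge2$. As $nf\to\infty$,
$$\log_p\nu(\GL_n(\FF_q))=\Big(\frac14+o(1)\Big)f^2\Big\lfloor\frac{n^2}4\Big\rfloor^2 .$$
In particular, $\GL_n(\FF_p)$ has $p^{(1/64+o(1))n^4}$ subgroups.
\end{corollary}

\begin{proof}
Put $m=\lfloor n^2/4\rfloor$. An off-diagonal block gives an elementary abelian subgroup of order $p^{fm}$, and hence the lower bound.

For $H\le\GL_n(\FF_q)$, the group $H/O_p(H)$ acts faithfully on the direct sum of the composition factors of $\FF_q^n$. By a theorem of Kov\'acs and Robinson \cite{KoR}, a finite completely reducible linear group of degree $n$ has a generating set of size at most $3n/2$. Since $O_p(H)$ is conjugate into the upper unitriangular group $U$, we get $\nu(\GL_n(\FF_q))\le q^{O(n^3)}\nu(U)$.

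We claim that $|H:H'|\le p^{fm}$ for every $H\le U$. Filter $U$ by the distinct positive weights $2^j-2^i$ of the positions $(i,j)$, so that each layer is a copy of $\FF_q$. Let $h_{ij}$ and $h'_{ij}$ be the dimensions over $\FF_p$ of the layers of $H$ and $H'$. The commutator of elements with lowest terms $\alpha e_{ij}$ and $\beta e_{jl}$ has lowest term $\alpha\beta e_{il}$. So $h'_{il}\ge\min(h_{ij},h_{jl})$. For each $t=1,\dots,f$, the pairs with $h'_{ij}<t\le h_{ij}$ therefore form a graph without triangles. Mantel's theorem gives $\sum(h_{ij}-h'_{ij})\le fm$, which is the claim.

So an abelian section $Z$ of $U$ has order at most $p^{fm}$. A subgroup of $Z$ needing exactly $j$ generators has at least $|\GL_j(\FF_p)|\ge p^{j^2}/4$ generating $j$-tuples. Hence $\nu(Z)\le\sum_{j=0}^{fm}4p^{j(fm-j)}\le4(fm+1)p^{f^2m^2/4}$. Theorem \ref{t.pgroup} completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
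\bibitem{AKZ} K. Adiprasito, D. Kazhdan, T. Ziegler, \emph{On the Schmidt and analytic ranks for trilinear forms}, preprint, 2021.
\bibitem{BMS} J. Balogh, R. Morris, W. Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. 28 (2015).
\bibitem{BL} G. M. Bergman, H. W. Lenstra, Jr., \emph{Subgroups close to normal subgroups}, J. Algebra 127 (1989).
\bibitem{Bra} J. Brakenhoff, \emph{Counting problems for number rings}, thesis, Leiden, 2009.
\bibitem{CM} A. Cohen, G. Moshkovitz, \emph{Structure vs.\ randomness for bilinear maps}, Discrete Analysis (2022).
\bibitem{DS} E. Detomi, P. Shumyatsky, \emph{On the commuting probability for subgroups of a finite group}, Proc. Roy. Soc. Edinburgh Sect. A 152 (2022).
\bibitem{Fla} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. 37 (1962).
\bibitem{Hig} G. Higman, \emph{Enumerating $p$-groups. I: Inequalities}, Proc. London Math. Soc. 10 (1960).
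\bibitem{IS} M. C. Iovanov, A. Sistko, \emph{Maximal subalgebras of finite-dimensional algebras}, arXiv:1705.00762.
\bibitem{Ish} S. Ishii, \emph{Moduli of subrings of a local ring}, J. Algebra 67 (1980).
\bibitem{KR} D. J. Kleitman, B. L. Rothschild, \emph{Asymptotic enumeration of partial orders on a finite set}, Trans. Amer. Math. Soc. 205 (1975).
\bibitem{KoR} L. G. Kov\'acs, G. R. Robinson, \emph{Generating finite completely reducible linear groups}, Proc. Amer. Math. Soc. 112 (1991).
\bibitem{Mum} D. Mumford, \emph{Pathologies IV}, Amer. J. Math. 97 (1975).
\bibitem{Pyb} L. Pyber, \emph{Enumerating finite groups of given order}, Ann. of Math. 137 (1993).
\bibitem{Rac} M. L. Racine, \emph{On maximal subalgebras}, J. Algebra 30 (1974).
\bibitem{RT} C. M. Roney-Dougal, G. Tracey, \emph{Subgroups of symmetric groups: enumeration and asymptotic properties}, preprint, 2025.
\bibitem{ST} D. Saxton, A. Thomason, \emph{Hypergraph containers}, Invent. Math. 201 (2015).
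\bibitem{Sch} I. Schur, \emph{Zur Theorie der vertauschbaren Matrizen}, J. Reine Angew. Math. 130 (1905).
\bibitem{SS} D. Sercombe, A. Shalev, \emph{Random generation of associative algebras}, arXiv:2009.01115.
\bibitem{Ser} J.-P. Serre, \emph{Algebraic Groups and Class Fields}, Springer, 1988.
\bibitem{Sim} C. C. Sims, \emph{Enumerating $p$-groups}, Proc. London Math. Soc. 15 (1965).
\bibitem{Sis} A. H. Sistko, \emph{Automorphism groups of finite-dimensional algebras acting on subalgebra varieties}, arXiv:1809.09760.
\end{thebibliography}

\end{document}
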